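\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Polynomial self-maps of complex affine space with dense orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\ge 3$. We prove that there exists a polynomial map $F:\C^N\to\C^N$ with an orbit which is dense in $\C^N$ for the Euclidean topology. The map is topologically mixing; in particular, its Fatou set is empty and no nonempty open set is attracted to infinity. For $N=3$ we give an explicit example of degree $6$ with integer coefficients. Its periodic points are dense, and the iterated images of any nonempty open set eventually contain each compact set which avoids one exceptional plane.
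\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}

Topological terms refer to the Euclidean topology unless the Zariski topology is named. We write $\|\cdot\|$ for the Euclidean norm and put $\log^+r:=\log\max\{1,r\}$. For positive quantities, $X\asymp Y$ means that $X/Y$ and $Y/X$ are bounded.

Let $F$ be a self-map of a space $M$, with iterates $F^n$. The \emph{orbit} of $p\in M$ is the set $\{F^n(p)\colon n\ge0\}$, and its \emph{backward orbit} is
$$\OO_F^-(p):=\bigcup_{n\ge 0}F^{-n}(p).$$
A \emph{history} of $p$ is a sequence $(p_j)_{j\ge0}$ with $p_0=p$ and $F(p_{j+1})=p_j$. The map $F$ is \emph{open at $p$} if it sends each neighborhood of $p$ onto a neighborhood of $F(p)$. It is \emph{topologically mixing} if, for all nonempty open sets $U$ and $V$, the set $F^n(U)$ meets $V$ for all large $n$.

For a polynomial map $F:\C^N\to\C^N$, the \emph{escaping set} consists of the points $p$ with $\|F^n(p)\|\to\infty$. The \emph{Fatou set} is the largest open subset of $\C^N$ on which the iterates, viewed as maps to $\PP^N(\C)$, are locally equicontinuous.

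\subsection{Dense orbits}

By a theorem of Amerik and Campana \cite{AC08}, a dominant polynomial self-map of $\C^N$ has a Zariski dense orbit unless it leaves invariant a nonconstant rational function. For the Euclidean topology, even the existence of one example is a problem.

\begin{que}\label{question}
Is there a polynomial map $F:\C^N\to\C^N$ which has a dense orbit?
\end{que}

The answer is negative for $N=1$: an orbit of an affine map is never dense, and for a polynomial of degree at least $2$ the escaping set contains a neighborhood of infinity. The usual classes of nonlinear maps in several variables also have a basin of attraction at infinity (see Section~\ref{subsection history}), and such a basin excludes dense orbits. To the best of our knowledge, Question~\ref{question} had not been answered for any $N\ge2$. We answer it for all $N\ge3$.

\begin{thm}\label{thm main}
Let $N\ge3$. There exist a polynomial map $F:\C^N\to\C^N$ and a hyperplane $\Pi\subset\C^N$ with the following property. For each nonempty open set $U\subseteq\C^N$ and each point $w\notin\Pi$, we have $w\in F^n(U)$ for all large $n$.
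\end{thm}

\begin{cor}\label{cor main}
The map $F$ from Theorem~\ref{thm main} is topologically mixing, and the points with a dense orbit form a dense $G_\delta$ subset of $\C^N$. The Fatou set of $F$ is empty, and its escaping set has empty interior.
\end{cor}

We do not settle the case $N=2$. Also, our maps are not invertible, so they do not answer the analogue of Question~\ref{question} for polynomial automorphisms.

\subsection{Earlier results on dense orbits and on basins at infinity}\label{subsection history}

Dense orbits are known to occur once one of the requirements in Question~\ref{question} is dropped. Among rational maps, the classical examples are the Latt\`es maps (see \cite{Mil06}). Among entire maps, Misiurewicz \cite{Mis81} proved that the Julia set of $e^z$ is the whole plane, so that $e^z$ has dense orbits. Forn\ae ss and Sibony \cite{FS97} obtained holomorphic automorphisms of $\C^N$, $N\ge2$, with dense orbits, and Arosio and L\'arusson \cite{AL19} extended this to a class of Stein manifolds. These automorphisms come from the Baire theorem in a space of holomorphic maps, a method which does not produce polynomials. On infinite-dimensional Banach spaces, polynomials with dense orbits were constructed by Peris \cite{Per03}.

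For polynomial maps of $\C^N$, the results that we know of point in the opposite direction. The escaping set has nonempty interior for nonlinear maps which extend holomorphically to $\PP^N$ \cite{BJ00}, for H\'enon maps \cite{FM89}, for regular automorphisms \cite{Sib99}, and for dominant maps of $\C^2$ whose topological degree is smaller than their first dynamical degree \cite{FJ11}. We refer to \cite{FS01} and \cite{Can18} for open problems in this area.

The closest earlier work is that of Dinh, Dujardin and Sibony \cite{DDS05}. They studied maps of $\C^2$ whose orbits are slowed down when they pass near points of indeterminacy at infinity, and they found examples with a whole interval of escape rates. In their setting infinity is still attracting. We use the same slowing effect, in a form strong enough to bring orbits back to a bounded region. It is produced by a homogeneous map of $\C^2$ whose two components have a common factor; the iteration of such maps was studied by DeMarco \cite{DeM05}.

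\subsection{An explicit map in dimension three}

Theorem~\ref{thm main} is deduced from the following more precise result.

\begin{thm}\label{thm explicit}
Let $f:\C^3\to\C^3$ be given by
\begin{equation}\label{eq f}
f(x,y,z)=(x^3+16)\cdot\bigl(x(1-y^2),\ (y-z)(y^2-2z^2),\ (y-z)y^2\bigr),
\end{equation}
and let $\Pi$ be the plane $y+z=0$. Then:
\begin{enumerate}
\item[(i)] each point of $\C^3\setminus\Pi$ has a dense backward orbit;
\item[(ii)] if $U\subseteq\C^3$ is open and nonempty and $K\subset\C^3\setminus\Pi$ is compact, then $K\subseteq f^n(U)$ for all large $n$;
\item[(iii)] the set of periodic points and the escaping set are both dense in $\C^3$.
\end{enumerate}
\end{thm}

\begin{rem}
An exceptional set is needed in (i) and (ii). Indeed,
$$(y+z)\circ f=2(x^3+16)(y-z)^2(y+z),$$
so a point of $\Pi$ which is not on the $x$-axis has all its preimages in $\Pi$.
\end{rem}

Here is the mechanism behind \eqref{eq f}. The ratio $y/z$ evolves under a Latt\`es map, so each open set eventually meets the plane $y=z$, where $(y,z)$ is sent to zero. A small nonzero value of $(y,z)$ does not stay small if $x$ escapes, because the factor $x^3+16$ makes it grow again. If $(y,z)$ then arrives very close to $(1,1)$, both $1-y^2$ and $y-z$ are small, and the orbit returns to a bounded region in one step.

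\subsection{Outline of the paper}

In Section~\ref{section three} we compute and estimate the preimages under $f$. We use them to show that the closure of a backward orbit contains the planes $x=0$ and $y=\pm1$, and then a normal family argument yields Theorem~\ref{thm explicit}. In Section~\ref{section higher} we pass to higher dimensions by means of a skew product, and we prove Theorem~\ref{thm main} and Corollary~\ref{cor main}.

\section{Dense orbits in dimension three}\label{section three}

Throughout this section $f$ is the map \eqref{eq f}. We write $v=(y,z)$ and
$$a(x):=x^3+16,\qquad H(v):=(y-z)\,(y^2-2z^2,\ y^2),$$
so that
$$f(x,v)=\bigl(x\,a(x)(1-y^2),\ a(x)H(v)\bigr).$$
The axis $A:=\{v=0\}$ satisfies $f(A)\subseteq A\subset\Pi$.

\subsection{The action on directions}\label{subsection directions}

For $v\ne0$, we call $[v]:=y/z\in\PP^1(\C)$ the \emph{direction} of $v$, and also of the point $(x,v)$. We have $H(v)=0$ exactly when $[v]=1$. For any other direction,
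$$[H(v)]=\varphi([v]),\qquad\text{where }\varphi(s):=1-\frac{2}{s^2}.$$
The critical points of $\varphi$ are $0$ and $\infty$, and
$$0\longmapsto\infty\longmapsto1\longmapsto-1\longmapsto-1 .$$
A rational map whose critical points are all strictly preperiodic has Julia set $\PP^1(\C)$, and then it maps each nonempty open set onto $\PP^1(\C)$ after finitely many iterations \cite[Corollaries~16.5 and~14.2]{Mil06}. Two facts follow. First, each backward orbit of $\varphi$ is dense. Second, each point of $\PP^1(\C)$ has a history converging to any prescribed repelling fixed point.

We will use the repelling fixed points $-1$ and $\beta:=1+i$. Since $\varphi'(s)=4/s^3$, their multipliers have moduli $4$ and $\sqrt2$. The orbit of a point of $\OO_\varphi^-(\beta)$ does not contain $1$, because the orbit of $1$ ends at $-1$.

If $[v]=\beta$, then the first component of $H(v)$ equals
\begin{equation}\label{eq beta}
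y^3(1-\beta^{-1})(1-2\beta^{-2})=i\,y^3 .
\end{equation}
Fix $\eta\in\C$ with $\eta^2=-i/16$, and let $\mathbf e:=(\eta,\eta/\beta)$. Then
\begin{equation}\label{eq cube}
f(0,t\mathbf e)=(0,t^3\mathbf e)\qquad\text{for all }t\in\C .
\end{equation}
In particular, $q:=(0,\mathbf e)$ is a fixed point outside $\Pi$. In the local coordinates $(x,y/z,y)$, the differential of $f$ at $q$ is triangular with diagonal entries $16+i$, $\varphi'(\beta)$ and $3$. Hence $q$ is repelling.

\subsection{Preimages}

We recall the following property of the local degree (see \cite[Chapter~5, Section~2]{GH78}). Let $g$ be a holomorphic map to $\C^N$, defined near a closed ball $B\subset\C^N$ with center $p$, and assume that $p$ is the only zero of $g$ in $B$. Then each holomorphic map which is close enough to $g$ uniformly on $B$ has a zero in $B$. In particular, a holomorphic map between open subsets of $\C^N$ is open at each point which is isolated in its fiber.

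\begin{lem}\label{lem preimages}
Let $(\xi,v')\in\C^3\setminus A$. Let $e=(\mu,\nu)\ne0$ satisfy $[e]\ne1$ and $\varphi([e])=[v']$. Define $\tau\in\C^*$ by $v'=\tau H(e)$, and let
\begin{equation}\label{eq Q}
Q(t):=\Bigl(1-\frac{16t^3}{\tau}\Bigr)(1-\mu^2t^2)^3-\frac{\xi^3}{\tau^4}\,t^{12}.
\end{equation}
\begin{enumerate}
\item[(i)] For $t\in\C$, there exists $x$ with $f(x,te)=(\xi,v')$ if and only if $Q(t)=0$. Any such $x$ satisfies $a(x)=\tau/t^3$.
\item[(ii)] At least one of these preimages satisfies $|a(x)|\ge4$.
\end{enumerate}
\end{lem}

\begin{proof}
The equation $f(x,te)=(\xi,v')$ is equivalent to the system
\begin{equation}\label{eq system}
a(x)t^3=\tau,\qquad x\tau(1-\mu^2t^2)=\xi t^3 .
\end{equation}
Cubing the second equation and substituting $x^3=\tau/t^3-16$ gives $Q(t)=0$.

Conversely, let $Q(t)=0$; then $t\ne0$. If $\mu^2t^2\ne1$, define $x$ by the second equation of \eqref{eq system}. The relation $Q(t)=0$ gives $x^3=\tau/t^3-16$, which is the first equation. If $\mu^2t^2=1$, then $\xi=0$, and any $x$ with $a(x)=\tau/t^3$ solves \eqref{eq system}. This proves (i).

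Write $Q(t)=\prod_k(1-t/t_k)$; there are at most $12$ factors. Comparing the coefficients of $t^3$ in the power series $\log Q(t)$, we get
$$\sum_k t_k^{-3}=\frac{48}{\tau}.$$
Therefore $|\tau/t_k^3|\ge4$ for some $k$, which proves (ii).
\end{proof}

\begin{cor}\label{cor open}
If $f^n(p)\notin A$, then the fiber of $f^n$ through $p$ is finite and $f^n$ is open at $p$. Consequently, if $J$ is the closure of a backward orbit of $f$, then
\begin{equation}\label{eq pullback}
f^n(p)\in J\setminus A\quad\Longrightarrow\quad p\in J .
\end{equation}
\end{cor}

\begin{proof}
The preimages of a point outside $A$ lie outside $A$. They have at most two directions, and these differ from $1$. By Lemma~\ref{lem preimages}, each direction carries finitely many of them. This gives the first assertion. If also $f^n(p)\in J$, then the image under $f^n$ of any neighborhood of $p$ meets the backward orbit. Hence the neighborhood itself meets it.
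\end{proof}

\begin{defi}
A preimage $(x,v)$ of a point outside $A$ is \emph{tame} if $|a(x)|\ge4$.
\end{defi}

\begin{lem}\label{lem size}
Let $\Sigma\subset\PP^1(\C)\setminus\{1\}$ be compact, and let $(x,v)$ be a tame preimage of $(\xi,v')$ with $[v]\in\Sigma$. Then
\begin{equation}\label{eq size v}
\log\|v'\|=3\log\|v\|+3\log^+|x|+O(1).
\end{equation}
If in addition $\|v\|\le1/2$, then
\begin{equation}\label{eq size x}
|x|\le\frac{|\xi|}{3}\qquad\text{and}\qquad\log^+|\xi|=4\log^+|x|+O(1).
\end{equation}
The implied constants depend only on $\Sigma$.
\end{lem}

\begin{proof}
By homogeneity, $\|H(v)\|\asymp\|v\|^3$ for $[v]\in\Sigma$. The inequality $|a(x)|\ge4$ gives $|a(x)|\asymp\max\{1,|x|\}^3$. Now \eqref{eq size v} follows from $v'=a(x)H(v)$. If $\|v\|\le1/2$, then $3/4\le|1-y^2|\le5/4$, and \eqref{eq size x} follows from $\xi=x\,a(x)(1-y^2)$.
\end{proof}

\subsection{The closure of a backward orbit}

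We fix $w\in\C^3\setminus\Pi$ and denote by $J$ the closure of $\OO_f^-(w)$. In this subsection, implied constants may depend on $w$. Our goal is the following statement.

\begin{pro}\label{pro planes}
The set $J$ contains the planes $x=0$, $y=1$ and $y=-1$.
\end{pro}

We begin by finding points of $\OO_f^-(w)$ at all large scales.

\begin{lem}\label{lem far}
For all large $j$ there are points $(X_j,V_j)\in\OO_f^-(w)$ such that
$$V_j\longrightarrow(1,1)\qquad\text{and}\qquad\log|X_j|=\frac{\log4}{3}\,j+O(1).$$
\end{lem}

\begin{proof}
Let $(s_j)_{j\ge0}$ be a history of the direction of $w$ which converges to $-1$. Since $s_0\ne-1$, we have $s_j\ne\pm1$ for all $j\ge1$. The map $\varphi$ is linearizable at $-1$ \cite[Theorem~8.2]{Mil06}, so
\begin{equation}\label{eq offset}
|s_j+1|\asymp4^{-j}.
\end{equation}

By Lemma~\ref{lem preimages}, the point $w$ has a history $(x_j,v_j)$ made of tame preimages with $[v_j]=s_j$. We apply Lemma~\ref{lem size} with $\Sigma=\{s_j\colon j\ge1\}\cup\{-1\}$. By \eqref{eq size v},
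$$3\log\|v_{j+1}\|\le\log\|v_j\|+O(1),$$
so $\|v_j\|$ is bounded. If $\|v_{j+1}\|>1/2$, then \eqref{eq size v} shows that $\log^+|x_{j+1}|=O(1)$. Otherwise \eqref{eq size x} applies. In both cases $\log^+|x_{j+1}|\le\frac14\log^+|x_j|+O(1)$, so $|x_j|$ is bounded. Using \eqref{eq size v} again, we get $3\log\|v_{j+1}\|=\log\|v_j\|+O(1)$, and thus $\|v_j\|\asymp1$.

Now we use the other preimage $-s_{j+1}$ of $s_j$ under $\varphi$. For large $j$, put $e_j:=(1,-1/s_{j+1})$. Then $[e_j]=-s_{j+1}\ne1$ and $e_j\to(1,1)$. By \eqref{eq offset}, $\|H(e_j)\|\asymp4^{-j}$. Hence $v_j=\tau_jH(e_j)$ with $|\tau_j|\asymp4^j$.

The polynomials \eqref{eq Q} attached to $(x_j,v_j)$ and $e_j$ therefore converge coefficientwise to $(1-t^2)^3$. By the theorem of Hurwitz, they have roots $t_j\to1$. Lemma~\ref{lem preimages} provides preimages $(X_j,V_j)$ of $(x_j,v_j)$ with
$$V_j=t_je_j\qquad\text{and}\qquad|X_j^3+16|=|\tau_j/t_j^3|\asymp4^j .\qedhere$$
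\end{proof}

Next we pull these points back towards the line \eqref{eq cube}. At each step $\log|x|$ is roughly divided by $4$, whereas $\log\|v\|$ is only divided by $3$. So $v$ is still small at the time when $x$ has become bounded.

\begin{lem}\label{lem scales}
There is a constant $C$ with the following property. For each sufficiently large real number $\gamma$, there exists $t\in\C^*$ such that $(0,t\mathbf e)\in J$ and
$$\bigl|\log|t|+3\gamma\bigr|\le C .$$
\end{lem}

\begin{proof}
We first choose the directions. Let $\Delta$ be a small open disc centered at $\beta$, whose closure does not contain $1$, such that the inverse branch $\psi$ of $\varphi$ fixing $\beta$ is a contraction of $\Delta$ into itself. Choose $\sigma\in\Delta$ and $m\ge1$ with $\varphi^m(\sigma)=1$. Since $1$ is not periodic, none of $\sigma,\dots,\varphi^{m-1}(\sigma)$ equals $1$. Since $\varphi^m$ is open and $[V_j]\to1$, there are points $\sigma_j\to\sigma$ with $\varphi^m(\sigma_j)=[V_j]$. For large $j$, the sequence
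\begin{equation}\label{eq history}
\varphi^m(\sigma_j),\ \dots,\ \varphi(\sigma_j),\ \sigma_j,\ \psi(\sigma_j),\ \psi^2(\sigma_j),\ \dots
\end{equation}
is a history of $[V_j]$. It converges to $\beta$ uniformly in $j$, and all its terms except the first lie in a compact set $\Sigma\subset\PP^1(\C)\setminus\{1\}$ which does not depend on $j$.

Let $\gamma\ge1$ and let $n$ be large. In the rest of the proof, implied constants are independent of $\gamma$, $n$ and the index $k$. By Lemma~\ref{lem far}, we can choose $j$ such that
$$T:=\log|X_j|=3^n\gamma+O(1).$$
Starting from $(x_0,v_0):=(X_j,V_j)$, take successive tame preimages $(x_k,v_k)$, for $1\le k\le n$, with the directions \eqref{eq history}. Put
$$l_k:=\log^+|x_k|,\qquad r_k:=-\log\|v_k\| .$$
Then $l_0=T$ and $r_0=O(1)$, and \eqref{eq size v} reads
\begin{equation}\label{eq rec}
r_k=\tfrac13r_{k-1}+l_k+O(1).
\end{equation}

We claim that $\|v_k\|\le1/2$ for $1\le k\le n$, provided that $\gamma$ is large. If $\|v_1\|>1/2$, then \eqref{eq rec} forces $l_1=O(1)$ and $r_1=O(1)$. So $(x_1,v_1)$ lies in a fixed bounded set, and so does its image $(X_j,V_j)$. This is false for large $T$. Hence $\|v_1\|\le1/2$, and \eqref{eq size x} and \eqref{eq rec} give $r_1=T/4+O(1)$. As $l_k\ge0$, we deduce from \eqref{eq rec} that
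$$r_k\ge3^{1-k}\,\frac T4-O(1)\ge\frac{3\gamma}{4}-O(1)\qquad\text{for }1\le k\le n .$$
This proves the claim.

Thus \eqref{eq size x} applies at each step, and $l_k=4^{-k}T+O(1)$ for $0\le k\le n$. Solving the recursion \eqref{eq rec}, we find
\begin{equation}\label{eq rn}
r_n=3^{-n}T\sum_{k=1}^n\Bigl(\frac34\Bigr)^k+O(1)=3\gamma\Bigl(1-\Bigl(\frac34\Bigr)^n\Bigr)+O(1).
\end{equation}

Now fix $\gamma$ and let $n\to\infty$. Put $k_0:=\lceil\log T/\log4\rceil$. Since $\log3<\log4$, we have $n-k_0\to\infty$. Also $l_{k_0}=O(1)$, so \eqref{eq size x} gives
$$|x_n|\le3^{k_0-n}|x_{k_0}|\longrightarrow0 .$$
Moreover $[v_n]\to\beta$. By \eqref{eq rn}, a subsequence of the end points $(x_n,v_n)\in\OO_f^-(w)$ converges to a point $(0,t\mathbf e)$ with $t\neq 0$ and $\log|t|=-3\gamma+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro planes}]
Let $E:=\{t\in\C^*\colon(0,t\mathbf e)\in J\}$. This set is closed in $\C^*$. By \eqref{eq cube} and \eqref{eq pullback}, it contains all cube roots of its elements. Let $0<|t_0|<1$. For large $m$, Lemma~\ref{lem scales} gives $t\in E$ with
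$$\bigl|\log|t|-3^m\log|t_0|\bigr|\le C .$$
One of the $3^m$-th roots of $t$ lies within $O(3^{-m})$ of $t_0$. Hence $E$ contains the punctured unit disc.

On the plane $x=0$, the map $f$ acts by $v\mapsto16H(v)$. Let $\Omega\subseteq\C^2$ be the basin of attraction of $0$ for this map. It is open, because $H$ is homogeneous of degree $3$. It is dense, because it contains each $v$ with $[v]\in\OO_\varphi^-(1)$. Therefore the nonzero $v\in\Omega$ with $[v]\in\OO_\varphi^-(\beta)$ are dense in $\C^2$. For such a $v$, the orbit of $(0,v)$ never has direction $1$, so it reaches a point $(0,t\mathbf e)$ with $0<|t|<1$. By \eqref{eq pullback}, $(0,v)\in J$. Hence $J$ contains the plane $x=0$.

Finally, a point with $y=\pm1$, $z\ne y$ and $a(x)\ne0$ is mapped to a point of the plane $x=0$ outside $A$. It belongs to $J$ by \eqref{eq pullback}. Such points are dense in the planes $y=\pm1$.
\end{proof}

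\subsection{Proof of Theorem~\ref{thm explicit}}

\begin{proof}[Proof of part \textup{(i)}]
We keep the notation $w$ and $J$. Suppose that a nonempty open ball $B\subset\C^3$ is disjoint from $J$. We now write $f^n=(x_n,v_n)=(x_n,y_n,z_n)$, where the components are viewed as functions on $B$.

\smallskip
\emph{Step 1: $y_n\to0$ locally uniformly on $B$.} By Proposition~\ref{pro planes} and \eqref{eq pullback}, each $y_n$ omits the values $1$ and $-1$. The points of $B$ with direction in $\OO_\varphi^-(1)$ are dense in $B$, and at each of them $y_n=0$ for all large $n$. The hyperbolic metric of $\C\setminus\{\pm1\}$ is complete. So the Schwarz--Pick lemma, applied on the complex lines through one of these points, shows that $(y_n)$ is locally bounded on $B$. Each limit function vanishes on a dense set, and hence identically.

After shrinking $B$, we have an integer $n_0$ such that
\begin{equation}\label{eq y small}
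|y_n|\le\tfrac12\qquad\text{on $B$, for all }n\ge n_0 .
\end{equation}

\smallskip
\emph{Step 2: $|x_n|\le3$ on $B$ for all $n\ge n_0$.} Let $S$ be the set of points of $B$ whose orbit avoids $A$ and whose direction lies in $\OO_\varphi^-(\beta)$. We check that $S$ is dense in $B$. The planes
$$P_s:=A\cup\{(x,v)\colon v\ne0,\ [v]=s\},\qquad s\in\OO_\varphi^-(\beta),$$
have a dense union. The orbit of a point of $P_s\setminus A$ never has direction $1$, so it can meet $A$ only if one of the polynomials $a(x\circ f^n)$ vanishes at that point. These polynomials equal $16$ at the origin, so none of them vanishes identically on $P_s$. By the Baire theorem, $S\cap P_s$ is dense in $B\cap P_s$.

It is thus enough to prove the bound at a point $p\in S$. We evaluate all functions at $p$. If $n\ge n_0$ and $|x_n|>3$, then $|a(x_n)|\ge\frac{11}{27}|x_n|^3\ge|x_n|$, and \eqref{eq y small} gives
$$|x_{n+1}|\ge\frac34\cdot\frac{11}{27}\,|x_n|^4\ge\frac{|x_n|^4}{4}.$$
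In particular $|x_{n+1}|/2\ge(|x_n|/2)^4$. So if the bound fails once, there is $\varepsilon>0$ such that $\log|a(x_n)|\ge\varepsilon4^n$ for all large $n$. For large $n$ we also have $[v_n]=\beta$. Hence $y_n\ne0$, and $y_{n+1}=i\,a(x_n)y_n^3$ by \eqref{eq beta}. It follows that
$$\frac{\log|y_{n+1}|}{3^{n+1}}\ge\frac{\log|y_n|}{3^n}+\frac\varepsilon3\Bigl(\frac43\Bigr)^n .$$
Therefore $|y_n|\to\infty$, which contradicts \eqref{eq y small}.

\smallskip
\emph{Step 3: expansion along the $x$-direction.} Let $b(x):=x\,a(x)$, so that
$$b'(x)=4x^3+16=4a(x)-48 .$$
Fix $p\in S$. For $n\ge n_0$, Step~2 and \eqref{eq y small} give $|b(x_n)|\le4$ at $p$. Hence $|x_n|\le1$ or $|a(x_n)|\le4$, and in both cases $|b'(x_n)|\ge12$.

Since $y_n(p)\to0$ and the direction of $f^n(p)$ is eventually $\beta$, we have $v_n(p)\to0$. At a point $(x,0)\in A$, the differential of $f$ is the diagonal matrix with entries $b'(x),0,0$. As the orbit of $p$ is bounded, there is $n_1\ge n_0$ with the following property. For $n\ge n_1$, the differential of $f$ at $f^n(p)$ sends each vector $(\dot x,\dot v)$ with $\|\dot v\|\le|\dot x|$ to a vector $(\dot x',\dot v')$ with
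$$|\dot x'|\ge10|\dot x|\qquad\text{and}\qquad\|\dot v'\|\le|\dot x|\le|\dot x'| .$$
Put $p':=f^{n_1}(p)$. By induction,
$$\Bigl|\frac{\partial(x\circ f^k)}{\partial x}(p')\Bigr|\ge10^k\qquad\text{for all }k\ge0 .$$
On the other hand, $f^{n_1}(B)$ is a neighborhood of $p'$ by Corollary~\ref{cor open}. By Step~2, all the functions $x\circ f^k$ are bounded by $3$ on this neighborhood. This contradicts the Cauchy estimates. Hence $J=\C^3$.
\end{proof}

\begin{proof}[Proof of parts \textup{(ii)} and \textup{(iii)}]
Since $q$ is repelling, it has arbitrarily small open neighborhoods $W$ on which there is an inverse branch $g:W\to W$ of $f$ with $g^k\to q$ uniformly and exponentially fast. Note that $W\subseteq f(W)$.

Let $U$ be open and nonempty. By (i), $U$ meets $\OO_f^-(q)$. By Corollary~\ref{cor open}, some $f^n(U)$ then contains a neighborhood $W$ as above. Again by (i), each point of $\C^3\setminus\Pi$ has an iterated preimage in $W$, so it is an interior point of some $f^m(W)$. The sets $f^m(W)$ increase with $m$, and (ii) follows by compactness.

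In particular, some $f^m(W)$ contains a nonempty open subset of $U$. Choosing a regular value of $f^m$ there, we obtain a ball $U'\subseteq U$ and a holomorphic inverse branch $h:U'\to W$ of $f^m$. The maps $h_k:=g^k\circ h$ are inverse branches of $f^{m+k}$, and they converge to $q$ uniformly on $U'$. By (i), there are $p\in U'$ and $l\ge1$ with $f^l(p)=q$. The point $p$ is an isolated zero of $f^l-q$. So, for large $k$, the map $f^l-h_k$ has a zero $p_k\in U'$. Then
$$f^{l+m+k}(p_k)=f^{m+k}(h_k(p_k))=p_k .$$
Hence the periodic points are dense.

Finally, the point $(0,2\mathbf e)\notin\Pi$ escapes by \eqref{eq cube}. Its backward orbit consists of escaping points, and it is dense by (i).
\end{proof}

\section{Dense orbits in higher dimensions}\label{section higher}

For $N=3$, Theorem~\ref{thm main} is contained in Theorem~\ref{thm explicit}. In this section $N=3+m$ with $m\ge1$, and we consider skew products
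\begin{equation}\label{eq F}
F:\C^3\times\C^m\longrightarrow\C^3\times\C^m,\qquad F(p,u):=\bigl(f(p),\ u+c(p)\bigr),
\end{equation}
where $c:\C^3\to\C^m$ is a polynomial map. It is a standard idea to prove the transitivity of such an extension by making the sums of $c$ along suitable orbits generate a dense semigroup; see for instance \cite{NP05}.

\subsection{The choice of the cocycle}

For positive integers $k$ and $j\geq 0$, let
$$\zeta_{k,j}:=\exp(2\pi ik/3^j),\qquad p_{k,j}:=(0,\zeta_{k,j}\mathbf e).$$
By \eqref{eq cube}, $(p_{k,j})_{j\ge0}$ is a history of $q$ which converges to $q$ exponentially fast.

\begin{lem}\label{lem cocycle}
Let $I$ be a nonempty finite set of positive integers prime to $3$, and let $\omega_k\in\C^m$ for $k\in I$. There is a polynomial map $c:\C^3\to\C^m$ such that $c(q)=0$ and
$$\sum_{j\ge1}c(p_{k,j})=\omega_k\qquad\text{for all }k\in I .$$
\end{lem}

\begin{proof}
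We may assume that $m=1$. We look for $c$ in the form $(t-1)P(t)$, where $t=y/\eta$ and $P\in\C[t]$. So we have to show that the linear map
$$\Lambda:\C[t]\longrightarrow\C^I,\qquad\Lambda(P):=\Bigl(\sum_{j\ge1}(\zeta_{k,j}-1)P(\zeta_{k,j})\Bigr)_{k\in I},$$
is surjective.

The set $Z:=\{\zeta_{k,j}\colon k\in I,\ j\ge0\}$ is compact, its only accumulation point is $1$, and its complement in $\C$ is connected. Fix $j_0$ with $3^{j_0}>\max I$, and fix $k\in I$. Since $\zeta_{k',j}$ has exact order $3^j$ for $k'\in I$, the equality $\zeta_{k',j}=\zeta_{k,j_0}$ holds only for $(k',j)=(k,j_0)$. By the theorem of Runge, there are polynomials $P_n$ which converge uniformly on $Z$ to the function equal to $(\zeta_{k,j_0}-1)^{-1}$ at $\zeta_{k,j_0}$ and to $0$ elsewhere. As $\sum_j|\zeta_{k',j}-1|<\infty$, the vectors $\Lambda(P_n)$ converge to the $k$-th basis vector. The image of $\Lambda$ is a linear subspace of $\C^I$, hence closed, so it equals $\C^I$.
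\end{proof}

\subsection{Proof of Theorem~\ref{thm main}}

Choose finitely many vectors $\omega_k$ which generate a dense subsemigroup of $\C^m$. For example, take $\pm\omega$ and $\pm\sqrt2\,\omega$, where $\omega$ runs through a basis of $\C^m$ over $\R$. Let $c$ be given by Lemma~\ref{lem cocycle}, and let $F$ be the map \eqref{eq F}. We prove the theorem for $F$ and the hyperplane $\Pi\times\C^m$.

By Corollary~\ref{cor open}, the fibers of $F^n$ over points outside $A\times\C^m$ are finite, so $F^n$ is open at each point of such a fiber. Hence \eqref{eq pullback} holds for $F$, with $A\times\C^m$ in place of $A$.

We first show that each point $(q,u_0)$ has a dense backward orbit. Let $J$ be the closure of that backward orbit. If $(q,u)\in J$, then $J$ contains the iterated preimages
$$\Bigl(p_{k,n},\ u-\sum_{j=1}^nc(p_{k,j})\Bigr),$$
and therefore also their limit $(q,u-\omega_k)$. By the choice of the $\omega_k$, the set $J$ contains $\{q\}\times\C^m$. Hence it contains $\OO_f^-(q)\times\C^m$, which is dense by Theorem~\ref{thm explicit}.

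Now let $w=(p,u)$ with $p\notin\Pi$. By Theorem~\ref{thm explicit}, $p$ has iterated preimages arbitrarily close to the repelling point $q$. So $p$ has a history $(p_j)$ which converges to $q$ exponentially fast. Since $c(q)=0$, the history
$$w_n:=\Bigl(p_n,\ u-\sum_{j=1}^nc(p_j)\Bigr)$$
of $w$ converges to some point $(q,u_0)$.

Let $U\subseteq\C^N$ be open and nonempty. It meets $\OO_F^-(q,u_0)$, so some $F^l(U)$ is a neighborhood of $(q,u_0)$. This neighborhood contains $w_n$ for all large $n$. Hence $w\in F^{l+n}(U)$ for all large $n$. \qed

\subsection{Proof of Corollary~\ref{cor main}}

Each nonempty open set $V$ contains a point outside the exceptional hyperplane, so $F$ is topologically mixing. In particular, the open set $\bigcup_{n\ge0}F^{-n}(V)$ is dense. The set of points with a dense orbit is the intersection of these sets as $V$ runs through a countable base of the topology. By the Baire theorem it is a dense $G_\delta$ set. None of its points escapes, so the escaping set has empty interior.

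Finally, fix two distinct points outside the exceptional hyperplane. For any nonempty open set $U$, however small, both of them lie in $F^n(U)$ for all large $n$. Therefore the iterates of $F$ are not equicontinuous at any point. \qed

\end{document}
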